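\documentclass[11pt]{article}
\usepackage[in]{fullpage}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\att}{\operatorname{att}}

\title{Monotone edge flips to an orientation of high vertex-connectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $k$-vertex-connected orientations of graphs through edge flips.
We prove that there is an absolute constant $c$ such that every orientation of a $ck$-connected graph can be made $k$-connected by flipping $O(k|V|)$ edges one at a time, without ever decreasing the vertex-connectivity.
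Under the same hypothesis, the edge-flip graph of $k$-connected orientations is connected.
Both the connectivity and the number of flips are optimal up to constant factors.
In an arbitrary graph, monotone flips lead from every orientation to a constant fraction of the largest vertex-connectivity of an orientation.
In contrast to edge-connectivity, the loss of a constant factor is unavoidable.
\end{abstract}

\section{Introduction}

Nash-Williams~\cite{NW} proved that a graph has a $k$-edge-connected orientation exactly when it is $2k$-edge-connected.
Ito et al.~\cite{Ito} showed that such an orientation can be reached from any other one by reversing single edges, with the edge-connectivity never going down.
They deduced that any two $k$-edge-connected orientations of a $(2k+2)$-edge-connected graph are joined by single reversals that preserve $k$-edge-connectivity.

This paper treats the same questions for vertex-connectivity, where even the existence of a good orientation is difficult.
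For $k\ge3$, it is NP-complete to decide whether a $k$-connected orientation exists~\cite{DdG}.
Thomassen~\cite{Tho89} conjectured in 1989 that sufficiently high connectivity forces one.
This was proved only recently~\cite{GJKV}, and the best published bound is quadratic in $k$~\cite{BBY}.
The tools used for edge flips also break down.
Reversing a directed cycle preserves the size of every directed edge cut, but it may destroy vertex-connectivity.

All graphs in this paper are finite and simple, and ``$k$-connected'' refers to vertex-connectivity.
We write $\kappa(D)$ for the vertex-connectivity of a directed graph $D$.
A \emph{flip} replaces an arc $(u,v)$ by $(v,u)$, and $D\to D'$ means that $D'$ arises from $D$ by one flip.
Our main theorem is as follows.
We have not tried to optimize the constant $c:=190080$.

\begin{theorem}\label{thm:main}
Let $k\ge1$, let $G=(V,E)$ be a $ck$-connected graph, and let $D_0$ be any orientation of $G$.
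Then there is a sequence $D_0\to D_1\to\dots\to D_\ell$ with $\ell\le36k|V|$ such that
\[
\kappa(D_0)\le\kappa(D_1)\le\dots\le\kappa(D_\ell)\qquad\text{and}\qquad\kappa(D_\ell)\ge k.
\]
No edge is flipped twice, and the sequence can be computed in polynomial time.
\end{theorem}

Both bounds have the right order.
The complete graph $K_{2k}$ is $(2k-1)$-connected and has no $k$-connected orientation.
If all edges of $K_{ck,\,n-ck}$ point to the side of size $ck$, then at least $k(n-ck)$ flips are needed.
Theorem~\ref{thm:main} contains a linear bound for Thomassen's problem, which we prove along the way (Theorem~\ref{thm:target}).

Our second result concerns the \emph{edge-flip graph} $\GG_k(G)$.
Its vertices are the $k$-connected orientations of $G$, and two of them are adjacent if they differ by one flip.

\begin{theorem}\label{thm:flip}
Let $k\ge1$ and let $G=(V,E)$ be $ck$-connected.
Then $\GG_k(G)$ is nonempty and connected.
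Two $k$-connected orientations that differ on $d$ edges are joined in $\GG_k(G)$ by a path of length at most $d+72k|V|$, which can be computed in polynomial time.
\end{theorem}

Connectivity $2k$ is not enough here, since $\GG_k(K_{2k+1})$ consists of at least two isolated vertices.
For $k\ge2$, we know of no earlier version of Theorem~\ref{thm:main} or~\ref{thm:flip}, even with $ck$ replaced by an arbitrary function of $k$.

Both theorems rest on a statement that holds in every graph.
It says that one can always move toward a sufficiently connected target without a detour.

\begin{theorem}\label{thm:direct}
Let $k\ge1$, let $D$ be an orientation of a graph $G$, and let $D^*$ be a $36k$-connected orientation of a spanning subgraph of $G$.
Then the arcs of $D$ whose reverses lie in $D^*$ can be flipped one by one, each exactly once, so that $\min\{\kappa,k\}$ never decreases.
A suitable order can be computed in polynomial time.
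\end{theorem}

Let $\kappa^*(G)$ be the largest vertex-connectivity of an orientation of $G$.
By Theorem~\ref{thm:direct}, monotone flips lead from every orientation to vertex-connectivity at least $\lfloor\kappa^*(G)/36\rfloor$.
For edge-connectivity they lead to the optimum itself~\cite{Ito}.
Our last result shows that the exact analogue is false, however many flips are allowed.

\begin{theorem}\label{thm:barrier}
For every $t\ge1$ there are a graph $G$ with $\kappa^*(G)\ge12t$ and an orientation $D$ of $G$ with $\kappa(D)=10t$ such that every orientation in the component of $D$ in $\GG_{10t}(G)$ has vertex-connectivity exactly $10t$.
In particular, $\GG_{10t}(G)$ is disconnected.
\end{theorem}

\subsection*{Related Work}

Greene and Zaslavsky~\cite{GZ} and Fukuda, Prodon, and Sakuma~\cite{FPS} showed that the strongly connected orientations of a $3$-edge-connected graph are connected under flips.
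Kobayashi~\cite{Kob} extended this to $k$-edge-connected orientations of $(2k+1)$-edge-connected graphs.
M\"uhlenthaler, Peyrille, and Szigeti~\cite{MPS} carried the results of~\cite{Ito} over to hypergraphs.

The closest predecessor of Theorem~\ref{thm:direct} is due to Hoppenot and Szigeti~\cite{HS}.
They proved its analogue for edge-connectivity, with a factor of about $2$ in place of $36$.
The idea of flipping toward a sparse target or its reverse is also theirs.
Their proof arranges all relevant tight cuts in one laminar family.
Vertex cuts cannot be uncrossed in this way, and we count along systems of disjoint paths instead.

Thomassen and Jackson conjectured that every $2k$-connected graph has a $k$-connected orientation~\cite{Tho89}.
Thomassen~\cite{Tho15} proved this for $k=2$.
Garamv\"olgyi, Jord\'an, Kir\'aly, and Vill\'anyi~\cite{GJKV} showed that connectivity $320k^2$ suffices, and Bai, Bang-Jensen, and Yan~\cite{BBY} improved this to $(8+o(1))k^2$.
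Belgi and Nutov~\cite{BN} showed that $(2+\varepsilon)k$ suffices when $k\ge C_\varepsilon\log|V|$.

Our construction of a target borrows from~\cite{GJKV} the idea of orienting two disjoint bases of a matroid with prescribed degrees, one of them reversed.
In place of the rigidity matroid we use a count matroid of Whiteley~\cite{Whi}, which Frank~\cite{Fra09} connected with rooted vertex-connectivity.
We also use the rounding method of Kir\'aly, Lau, and Singh~\cite{KLS}.

\subsection*{Organization}
Section~\ref{sec:pre} collects notation and tools.
Section~\ref{sec:deduce} derives Theorems~\ref{thm:main} and~\ref{thm:flip} from Theorem~\ref{thm:direct} and the existence of a target.
Theorem~\ref{thm:direct} is proved in Section~\ref{sec:direct}, and the target is constructed in Section~\ref{sec:target}.
Section~\ref{sec:barrier} proves Theorem~\ref{thm:barrier}, and Section~\ref{sec:conclusion} lists open questions.

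\section{Preliminaries}\label{sec:pre}

\subsection{Directed Graphs}

Throughout, $n=|V|$.
A directed graph $D$ on $V$ is \emph{$k$-connected} if $n>k$ and $D-Z$ is strongly connected for every $Z\subseteq V$ with $|Z|<k$.
For $X\subseteq V$, let $N^+(X)$ be the set of vertices outside $X$ that receive an arc from $X$, and put $N^+[X]:=X\cup N^+(X)$.
The set $N^-(X)$ is defined symmetrically.
If $D$ is $k$-connected and $X\neq\emptyset$, then
\begin{equation}\label{eq:nbr}
|N^+(X)|\ge\min\{k,\,n-|X|\},
\end{equation}
and the same holds for $N^-(X)$.
Paths are directed.
The \emph{inner} vertices of a path are all but its first and last.

\begin{theorem}[Mader~\cite{Mad}]\label{thm:mader}
A $k$-connected directed graph on $n\ge4k+3$ vertices from which no arc can be deleted without losing $k$-connectivity has at most $2kn$ arcs.
\end{theorem}

\subsection{Count Matroids}

Let $H$ be a bipartite multigraph with sides $\cU$ and $\cP$, and let $q\ge1$ be an integer.
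For a nonempty edge set $J$, let $\cU(J)$ and $\cP(J)$ be the sets of nodes it meets on the two sides, and define
\[
f(J):=q\,(|\cU(J)|-1)+|\cP(J)|.
\]
This function is positive, nondecreasing, and submodular on intersecting pairs.
Let $i\in\{1,2\}$.
By a theorem of Edmonds~\cite{Edm70} (see also~\cite{FraBook}), the edge sets $I$ with $|J|\le i f(J)$ for all nonempty $J\subseteq I$ are the independent sets of a matroid $M_i$.
Its independence polytope is given by $0\le y\le1$ and $y(J)\le i f(J)$ for all nonempty $J$.

If $I$ is independent in $M_2$, then half its incidence vector lies in the polytope of $M_1$.
Thus every subset of $I$ has size at most twice its rank in $M_1$.
By the matroid partition theorem~\cite{Edm65}, $I$ splits into two independent sets of $M_1$.

The next lemma is a simple case of the method in~\cite{KLS}.
We write $\delta(w)$ for the set of edges at a node $w$.

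\begin{lemma}\label{lem:round}
Let $y$ lie in the base polytope of a matroid on the edge set of a loopless multigraph.
Then some base $B$ satisfies $|B\cap\delta(w)|<y(\delta(w))+4$ for every node $w$.
\end{lemma}

\begin{proof}
Initially, all nodes are \emph{active}.
Consider the points $z$ of the base polytope that agree with all coordinates fixed so far and satisfy $z(\delta(w))=y(\delta(w))$ for every active $w$.
Take a vertex $z$ of this polytope and fix its integral coordinates.
If all coordinates are integral, stop.

Otherwise let $E_0$ be the set of fractional coordinates.
By standard uncrossing, $z$ is determined on $E_0$ by the equations of active nodes and a chain of tight rank constraints that are linearly independent on $E_0$.
Ranks are integers, so each member of the chain adds at least two elements of $E_0$ to the previous one.
Hence the chain has at most $|E_0|/2$ members, and at least $|E_0|/2$ active nodes meet $E_0$.
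One of these nodes meets at most four edges of $E_0$.
Make it inactive and repeat.
From then on, its degree can increase only by less than $4$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:flip}}\label{sec:deduce}

We use Theorem~\ref{thm:direct} and the following result, which is proved in Section~\ref{sec:target}.

\begin{theorem}\label{thm:target}
Every $5280k$-connected graph has a $k$-connected orientation, and one can be computed in polynomial time.
\end{theorem}

Let $G$ be $ck$-connected.
Since $c=36\cdot5280$, it has a $36k$-connected orientation.
Delete arcs from it for as long as it remains $36k$-connected, and call the result $D^*$.
By Theorem~\ref{thm:mader}, $D^*$ has at most $72kn$ arcs.
The reverse of $D^*$ has the same properties.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
After reversing $D^*$ if necessary, $D_0$ disagrees with $D^*$ on at most $36kn$ edges.
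Flip these edges in the order given by Theorem~\ref{thm:direct}, and stop at the first $k$-connected orientation.
One is reached, because the last orientation in the full sequence contains $D^*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flip}]
Let $D_1$ and $D_2$ be $k$-connected orientations that differ on $d$ edges.
After reversing $D^*$ if necessary, their numbers of disagreements with $D^*$ add up to at most $72kn$.
Theorem~\ref{thm:direct} joins $D_i$ in $\GG_k(G)$ to the orientation $D_i'$ that contains $D^*$ and agrees with $D_i$ elsewhere.
The orientations $D_1'$ and $D_2'$ differ on at most $d$ edges, none of which is used by $D^*$.
These edges can be flipped in any order.
\end{proof}

\section{Proof of Theorem~\ref{thm:direct}}\label{sec:direct}

It suffices to find one flip at a time.

\begin{proposition}\label{prop:step}
Let $k\ge1$, let $D$ be a $k$-connected orientation of $G$, and let $D^*$ be a $36k$-connected orientation of a spanning subgraph of $G$.
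Let $W$ be the set of arcs of $D$ whose reverses lie in $D^*$.
If $W\ne\emptyset$, then $D-e$ is $k$-connected for some $e\in W$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:direct}]
Suppose that the current orientation $D$ still disagrees with $D^*$, and put $j:=\min\{\kappa(D),k\}$.
If $j=0$, flip any arc on which they disagree.
Otherwise flip the arc given by Proposition~\ref{prop:step} with $j$ in place of $k$.
It can be found by testing every arc of $W$.
The result is $j$-connected and has one disagreement fewer.
\end{proof}

\subsection{Proof Outline}

For the rest of this section, suppose that Proposition~\ref{prop:step} fails.
Neighborhoods refer to $D$.
Every vertex has at least $36k$ in-neighbors and $36k$ out-neighbors in $D^*$, and $G$ is simple, so $n\ge72k+1$.

We consider the minimal small sets with exactly $k$ out-neighbors or exactly $k$ in-neighbors, which we call cores.
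If there are $t$ cores, then the target forces at least $35kt$ incidences between cores and arcs of $W$.
On the other hand, most of these arcs lie on only $O(kt)$ paths, which form two internally disjoint families.
Each core has a bottleneck of size $k$, so these paths cannot visit the cores often enough.

\subsection{Basic Properties}

A nonempty set $X$ is \emph{out-tight} if $|N^+(X)|=k$, and \emph{in-tight} if $|N^-(X)|=k$.
Every statement below about out-tight sets has a symmetric version for in-tight sets.

\begin{lemma}\label{lem:uncross}
Let $X$ and $Y$ be out-tight, with $X\cap Y\ne\emptyset$ and $|X\cup Y|\le n-k$.
Then $X\cap Y$ and $X\cup Y$ are out-tight, and $N^+[X\cap Y]=N^+[X]\cap N^+[Y]$.
\end{lemma}

\begin{proof}
We have $N^+[X\cup Y]=N^+[X]\cup N^+[Y]$ and $N^+[X\cap Y]\subseteq N^+[X]\cap N^+[Y]$.
Therefore
\[
2k=|N^+(X)|+|N^+(Y)|\ge|N^+(X\cup Y)|+|N^+(X\cap Y)|\ge2k,
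\]
where the last step uses~\eqref{eq:nbr}.
Equality holds throughout.
\end{proof}

An arc $(u,v)$ is \emph{private} for an out-tight set $X$ if $u\in X$, $v\notin X$, and no other arc goes from $X$ to $v$.
It is private for an in-tight set $X$ if $u\notin X$, $v\in X$, and no other arc goes from $u$ to $X$.

\begin{lemma}\label{lem:witness}
For every $e=(u,v)\in W$ there is a partition $(A_e,S_e,B_e)$ of $V$ with $u\in A_e$, $v\in B_e$, and $|S_e|=k-1$ such that
\[
N^+(A_e)=S_e\cup\{v\},\qquad N^-(B_e)=S_e\cup\{u\},
\]
and $e$ is private for both $A_e$ and $B_e$.
\end{lemma}

\begin{proof}
Since $D-e$ is not $k$-connected, there is a partition $(A,S,B)$ with $|S|\le k-1$ such that $e$ is the only arc from $A$ to $B$.
One of $A$ and $B$ has at least two vertices.
Hence deleting $S\cup\{u\}$ or $S\cup\{v\}$ destroys the strong connectivity of $D$, and so $|S|=k-1$.
The two equalities follow from~\eqref{eq:nbr}.
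\end{proof}

An \emph{out-core} is an inclusionwise minimal out-tight set of size at most $(n-k+1)/2$.
\emph{In-cores} are defined symmetrically.
Two intersecting out-cores would have a union of size at most $n-k$, so Lemma~\ref{lem:uncross} shows that distinct out-cores are disjoint.
The same holds for in-cores.

Let $t^+$ and $t^-$ be the numbers of out-cores and in-cores, and put $t:=t^++t^-$.
For $e\in W$ we have $|A_e|+|B_e|=n-k+1$, so one of $A_e$ and $B_e$ contains a core.
Thus $t\ge1$.

\subsection{Covering Private Arcs by Paths}

For $r\in V$, let $\cT_r^+$ be the family of out-tight sets $X$ with $r\notin N^+[X]$.
Define $\cT_r^-$ symmetrically.
If $X,Y\in\cT_r^+$ intersect, then $r\notin N^+[X\cup Y]$, and~\eqref{eq:nbr} forces $|X\cup Y|<n-k$.
So Lemma~\ref{lem:uncross} applies, and $X\cap Y$ and $X\cup Y$ belong to $\cT_r^+$.

\begin{lemma}\label{lem:laminar}
Let $\cL$ be a maximal laminar subfamily of $\cT_r^+$.
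Every arc that is private for a member of $\cT_r^+$ is private for a member of $\cL$.
\end{lemma}

\begin{proof}
Say that two sets \emph{cross} if they intersect and neither contains the other.
Among the members of $\cT_r^+$ for which $e=(u,v)$ is private, choose $X$ to cross as few members of $\cL$ as possible.
If $X$ crosses none, then $X\in\cL$ by maximality.

Suppose that $X$ crosses $Y\in\cL$.
Since $\cL$ is laminar, both $X\cap Y$ and $X\cup Y$ cross fewer members of $\cL$ than $X$ does.
If $u\in Y$, then $e$ is private for $X\cap Y$.
If $u\notin Y$, then $v\notin N^+[X\cap Y]$, so $v\notin N^+[Y]$ by Lemma~\ref{lem:uncross}, and $e$ is private for $X\cup Y$.
Both cases contradict the choice of $X$.
\end{proof}

\begin{lemma}\label{lem:paths}
There is a family of at most $k(2t^++3)$ paths in $D$ such that no vertex is an inner vertex of two of them, and every arc that is private for a member of $\cT_r^+$ lies on one of them.
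\end{lemma}

\begin{proof}
Take $\cL$ as in Lemma~\ref{lem:laminar} and view it as a rooted forest under inclusion.
Its leaves are disjoint.
Each leaf contains an out-core or has size greater than $(n-k+1)/2$.
At most two leaves are that large, so there are at most $t^++2$ leaves.

Partition $\cL$ into maximal chains $Y_1\subsetneq\dots\subsetneq Y_m$ in which $Y_i$ is the only child of $Y_{i+1}$.
The bottom of such a chain is a leaf or has at least two children.
Hence there are at most $2t^++3$ chains.
The sets $Y_m-Y_1$ belonging to different chains are disjoint.

Fix a chain and a vertex $y\in Y_1$.
By Menger's theorem, there are $k$ internally disjoint paths from $y$ to $r$.
For each $i$, all of them meet $N^+(Y_i)$, which has $k$ vertices and contains neither $y$ nor $r$.
Thus each path leaves $Y_i$ exactly once, and every vertex of $N^+(Y_i)$ is the head of one of these $k$ leaving arcs.
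In particular, every private arc of $Y_i$ is among them.

From each path, keep the part that begins with its arc leaving $Y_1$ and ends with its arc leaving $Y_m$.
These $k$ subpaths contain the private arcs of the whole chain, and their inner vertices lie in $Y_m-Y_1$.
Doing this for every chain gives the required family.
\end{proof}

\begin{lemma}\label{lem:visits}
Consider $h$ paths in $D$ such that no vertex is an inner vertex of two of them.
At most $kt^++2h$ of their arcs enter an out-core, and at most $kt^-+2h$ of their arcs leave an in-core.
\end{lemma}

\begin{proof}
Let an arc of a path $P$ enter an out-core $L$, and follow $P$ to the next vertex $s$ outside $L$.
The out-cores are disjoint.
So for at most two such arcs of $P$, the vertex $s$ does not exist or is the last vertex of $P$.
For every other such arc, $s$ is an inner vertex of $P$ and lies in $N^+(L)$.
The pair $(L,s)$ then determines $P$ and the arc, and there are $kt^+$ such pairs.
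The second bound follows by reversing all arcs.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:step}}

An \emph{incidence} is a pair $(L,e)$ with $e\in W$ such that either $L$ is an out-core and $e$ enters $L$, or $L$ is an in-core and $e$ leaves $L$.

An out-core $L$ satisfies $n-|L|\ge36k$, so by~\eqref{eq:nbr} it has at least $36k$ out-neighbors in $D^*$.
At least $35k$ of them are not in $N^+(L)$.
Each of these sends an arc of $W$ into $L$.
The same reasoning applies to in-cores, so there are at least $35kt$ incidences.

Call an incidence $(L,e)$ with $e=(u,v)$ \emph{good} for a vertex $r$ if $r\notin S_e\cup\{u,v\}$.
This excludes only $k+1<n/36$ vertices.
By averaging, some $r$ has more than
\[
\tfrac{35}{36}\cdot35kt>34kt
\]
good incidences.
Fix such an $r$.

For a good incidence $(L,e)$, either $r\in B_e$ and $A_e\in\cT_r^+$, or $r\in A_e$ and $B_e\in\cT_r^-$.
In the first case, $e$ lies on one of the paths from Lemma~\ref{lem:paths}.
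By Lemma~\ref{lem:visits}, this case accounts for at most $kt+4k(2t^++3)$ incidences.
Symmetrically, the second case accounts for at most $kt+4k(2t^-+3)$.
The total is at most
\[
10kt+24k\le34kt,
\]
a contradiction.
\qed

\section{Construction of a Target (Proof of Theorem~\ref{thm:target})}\label{sec:target}

Put $q:=22k$ and $p:=2q$.
Then $G$ is $120p$-connected.

\subsection{Proof Outline}

We orient edges gradually and let $F$ be the set of arcs chosen so far.
An edge is \emph{fixed} if it has been oriented, and \emph{free} otherwise.
A set $X\subseteq V$ is \emph{robust} if, for every $Z\subseteq V$ with $|Z|<k$, the set $X-Z$ lies in one strong component of $(V,F)-Z$.

We maintain a partition $\cU$ of $V$ whose parts are \emph{singletons} and \emph{clusters}.
Each cluster $X$ has a set $\att(X)\subseteq V-X$ of \emph{attached} vertices.
For every $s\in\att(X)$, two arcs of $F$ are \emph{designated} for $X$: one from $X$ to $s$ and one from $s$ to $X$.
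The following conditions will hold.
\begin{description}
\item[(C1)] Every cluster is robust and has at least $13p$ vertices.
\item[(C2)] Every fixed edge between different parts joins some cluster $X$ to a vertex of $\att(X)$.
\item[(C3)] Every vertex of a cluster $X$ is incident with at most $9$ arcs designated for $X$.
\item[(C4)] For every singleton $\{s\}$ and every cluster $X$, at most half of the edges between $s$ and $X$ are fixed.
\end{description}
At the start, $F=\emptyset$ and all parts are singletons.

Suppose that some cluster $X$ has $|V-X|<13p$.
Then every vertex outside $X$ is a singleton with at least $107p$ neighbors in $X$.
By (C4), it has at least $2k$ free edges to $X$, and we orient $k$ of them each way.
Now $V$ is robust, and any orientation extending $F$ is $k$-connected.
It therefore suffices to prove the following.

\begin{proposition}\label{prop:merge}
Suppose that (C1)--(C4) hold and that every cluster $X$ has $|V-X|\ge13p$.
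Then we can fix further edges and merge at least two parts into a cluster so that (C1)--(C4) still hold.
\end{proposition}

To prove it, we give each part a supply of free edges and record them in a weighted bipartite graph.
A densest piece of this graph yields two disjoint bases of a count matroid.
Their orientations make the union of the parts in that piece robust.

\subsection{Links and the Auxiliary Graph}

We first give each part a list of free edges leaving it.
By (C2) and (C4), a singleton has at least $60p$ free edges, and we list $60p$ of them.

For a cluster $X$, K\H{o}nig's theorem gives a matching of size $13p$ between $X$ and $V-X$, since a smaller vertex cover would disconnect $G$.
List all edges $as$ of this matching, where $a\in X$, except those for which
\begin{itemize}
\item $s\in\att(X)$, or
\item $a$ is incident with an arc designated for $X$, or
\item $a$ is attached to another cluster.
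\end{itemize}
The listed edges are free by (C2).
Put $N:=\sum_X|\att(X)|$.
Each pair $(X,s)$ with $s\in\att(X)$ causes at most four exceptions, so there are at most $4N$ exceptions in total.

An edge lies in at most two lists.
Consider the multigraph on $\cU$ formed by the edges that lie in two lists.
Orient it so that in-degree and out-degree differ by at most one at every part, and leave each edge only in the list of its tail.
A list of size $\ell$ retains at least $\lfloor\ell/2\rfloor$ edges.
Shorten each singleton's list to exactly $30p$ edges.
The edges that remain in the list of a part are its \emph{links}.

We now define a bipartite multigraph $H$ with edge weights $x$.
One side is $\cU$.
The other side $\cP$ contains two \emph{points} $s'$ and $s''$ for each $s\in V$.
There are three kinds of edges.
\begin{itemize}
\item If $s\in U\in\cU$, then $U$ is joined to each of $s'$ and $s''$ by two \emph{home edges} of weight $1$.
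\item If $s\in\att(X)$, then $X$ is joined to $s''$ by two \emph{attachment edges} of weight $1$.
\item A link $as$ of $U$, where $a\in U$, gives an edge $Us'$, which we also call a link.
Its weight is $1/30$ if $U$ is a singleton and $1/6$ if $U$ is a cluster.
\end{itemize}
The total weight between a part and a point is at most $2$.
The total weight at a singleton is $p+4$.
If there are $m$ clusters, their links weigh at least $(m(13p-1)-4N)/12\ge mp-N/3$, and their attachment edges weigh $2N$.
Consequently,
\begin{equation}\label{eq:dense}
x(E(H))\ge p|\cU|+2|\cP|>2f(E(H)),
\end{equation}
where $f$ is the function from Section~\ref{sec:pre}.

\subsection{Two Oriented Bases}

Choose a nonempty $Y\subseteq E(H)$ that minimizes $\lambda:=2f(Y)/x(Y)$.
By~\eqref{eq:dense}, $\lambda<1$.
Let $y$ be the restriction of $\lambda x$ to $Y$.
Then $y(J)\le2f(J)$ for all nonempty $J\subseteq Y$, with equality for $J=Y$.
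Thus $y$ lies in the base polytope of the restriction of $M_2$ to $Y$, whose rank is $2f(Y)$.

Put $\cA:=\cU(Y)$, and let $X^*$ be the union of the parts in $\cA$.
This will be the new cluster.
An edge set $J$ that meets only one part has $x(J)\le2f(J)$, so $|\cA|\ge2$.
Comparing $Y$ with the set obtained by deleting the edges at one node gives
\begin{equation}\label{eq:mass}
y(\delta(U))\ge p\quad(U\in\cA),\qquad y(\delta(w))\ge2\quad(w\in\cP(Y)).
\end{equation}

\begin{lemma}\label{lem:size}
$|X^*|\ge13p$.
\end{lemma}

\begin{proof}
We may assume that $\cA$ consists of singletons.
By~\eqref{eq:mass}, each of them has at least $30(p-4)$ links in $Y$, and these end at distinct points.
Hence $|\cP(Y)|\ge30(p-4)$.
Moreover,
\[
p(|\cA|-1)+2|\cP(Y)|=y(Y)\le(p+4)|\cA|.
\]
So $4|\cA|\ge59p-240\ge52p$, because $p\ge44$.
\end{proof}

Apply Lemma~\ref{lem:round} to $y$ to obtain a base $B$.
Split it into sets $B_1$ and $B_2$ that are independent in $M_1$.
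Both have size exactly $f(Y)$.
Every singleton has degree at most $p+7$ in $B$.

Define $\rho\colon\cA\to\mathbb{Z}_{\ge0}$ with total $q$ as follows.
If $\cA$ contains a cluster, give it the value $q$.
Otherwise give $q$ singletons the value $1$, which is possible by Lemma~\ref{lem:size}.
All other values are $0$.

Orient each $B_i$ so that every point of $\cP(Y)$ has out-degree $1$ and every $U\in\cA$ has out-degree $q-\rho(U)$.
This is possible by Hall's theorem.
Indeed, the prescribed out-degrees add up to $f(Y)=|B_i|$, and over the nodes met by a nonempty $J\subseteq B_i$ they add up to at least $f(J)\ge|J|$.
Note that
\begin{equation}\label{eq:nine}
\text{a singleton has total in-degree at most $p+7-2(q-1)=9$ in $B_1$ and $B_2$.}
\end{equation}

We now extend $F$.
Each link in $B_1$ is oriented in $G$ as it is in $B_1$, and each link in $B_2$ is oriented opposite to its direction in $B_2$.
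Distinct links are distinct free edges, so this is consistent.

\subsection{Validity of the Merge}

\begin{lemma}\label{lem:robust}
$X^*$ is robust.
\end{lemma}

\begin{proof}
Suppose not.
Then there is a partition $(P,Z,Q)$ of $V$ with $|Z|<k$ such that $P$ and $Q$ both meet $X^*$ and $F$ has no arc from $P$ to $Q$.
By (C1), every part in $\cA$ is either a singleton contained in $Z$ or meets exactly one of $P$ and $Q$.
Let $\cA_P$ and $\cA_Q$ be the sets of parts in $\cA$ that meet $P$ and $Q$, respectively.
One of them has $\rho$-value at most $q/2$.
We treat the case $\rho(\cA_P)\le q/2$ using $B_1$.
The other case is symmetric, using $B_2$ and the reverse of $F$.

Let $J$ be the set of edges of $B_1$ incident with $\cA_P$, and let $h$ be the number of points whose outgoing edge ends in $\cA_P$.
The set $J$ is nonempty and independent in $M_1$, so
\[
q|\cA_P|-\rho(\cA_P)+h=|J|\le q(|\cA_P|-1)+|\cP(J)|.
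\]
Hence $|\cP(J)|-h\ge q/2=11k$.
In other words, at least $11k$ points receive an edge from some $U\in\cA_P$ and send their outgoing edge to some $U'\notin\cA_P$.

For such a point, which is a copy of a vertex $s$, the two edges give a walk in $F$ from a vertex $a\in U$ through $s$ to a vertex $a'\in U'$.
Here a link is replaced by its arc, an attachment edge by the designated arc of the required direction, and a home edge by a step of length zero.
Since $a\in P\cup Z$ and $a'\in Q\cup Z$, the walk meets $Z$.

A vertex $z\in Z$ plays the role of $s$ in at most two of these walks.
We claim that it is an end other than $s$ in at most nine of them.
If $\{z\}$ is a singleton, then $z$ can only play the role of $a'$, and the claim follows from~\eqref{eq:nine}.
If $z$ lies in a cluster $X$, then each such walk uses its own link of $X$ or arc designated for $X$ at $z$.
By (C3) and the choice of the links, there are at most nine of those.
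Therefore $11k\le11|Z|$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:merge}]
Replace the parts in $\cA$ by the cluster $X^*$.
Lemmas~\ref{lem:size} and~\ref{lem:robust} give (C1).

A vertex $s\notin X^*$ becomes attached to $X^*$ in two cases.
If it was attached to a cluster in $\cA$, we keep the two designated arcs of one such cluster.
Otherwise we attach it if $s'\in\cP(Y)$.
In that case, all edges of $Y$ at $s'$ are links.
The edge leaving $s'$ in $B_1$ gives an arc from $s$ to $X^*$, and the edge leaving $s'$ in $B_2$ gives an arc from $X^*$ to $s$.
We designate these two arcs.
The other clusters keep their attachments.
Every newly fixed edge lies inside $X^*$ or joins $X^*$ to an attached vertex, so (C2) holds.

A vertex of a former cluster is incident with at most one link of that cluster, and with none if it already had a designated arc of that cluster.
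A former singleton receives at most nine designated arcs by~\eqref{eq:nine}.
This gives (C3).

For (C4), let $\{s\}$ be a singleton outside $X^*$.
A cluster in $\cA$ to which $s$ was attached has no link to $s$, so it remains true that at most half of its edges to $s$ are fixed.
By (C2), all edges between $s$ and the other parts in $\cA$ were free.
Suppose that $d\ge1$ of them are links in $Y$.
By~\eqref{eq:mass}, $2\le y(\delta(s'))\le d/6$.
Lemma~\ref{lem:round} shows that the number of them now fixed is less than
\[
y(\delta(s'))+4\le3\,y(\delta(s'))\le d/2.
\]
Summing over the parts in $\cA$ gives (C4) for $s$ and $X^*$.
No edge between $s$ and another cluster has changed.
\end{proof}

Each merge reduces the number of parts, so fewer than $n$ merges are needed.
The set $Y$ can be found by submodular function minimization.
The other steps use only matchings, matroid partition, and linear programming over a matroid polytope.
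Thus the construction runs in polynomial time, and Theorem~\ref{thm:target} follows.
\qed

\section{Proof of Theorem~\ref{thm:barrier}}\label{sec:barrier}

A \emph{block} is a copy of the tournament on $\mathbb{Z}_{24t+1}$ in which $i$ has arcs to $i+1,\dots,i+12t$.
It is $12t$-connected, because after deleting fewer than $12t$ vertices, each remaining vertex has an arc to the next remaining one.

We build $D$ from two disjoint \emph{halves}, indexed by $\sigma\in\{1,2\}$.
Half $\sigma$ contains three disjoint blocks $A_{\sigma1}$, $A_{\sigma2}$, and $C_\sigma$.
For each $i\in\{1,2\}$ it also contains $8t$ \emph{connectors}, each with $12t$ in-neighbors and $12t$ out-neighbors in each of $A_{\sigma i}$ and $C_\sigma$.

The halves are joined by \emph{cross arcs}.
For $\sigma\ne\tau$ and $j\in\{1,2\}$, choose $5t$ \emph{heads} in $A_{\tau j}$.
Each of the first $t$ receives one arc from $A_{\sigma1}$ and one from $A_{\sigma2}$.
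Each of the other $4t$ receives one arc from $C_\sigma$.
The tails of all cross arcs are distinct and are not heads.
Let $G$ be the underlying graph of $D$.

Obtain $D^*$ from $D$ by reversing, for $\sigma\ne\tau$, the cross arcs from $A_{\sigma i}$ to $A_{\tau j}$ with $i\ne j$, and half of the cross arcs from $C_\sigma$ to each $A_{\tau j}$.
In $D^*$, every vertex has at most one entering and at most one leaving cross arc.
Every block has four times $t$ entering and four times $t$ leaving cross arcs, that is, $4t$ of each.

\begin{lemma}\label{lem:example}
$D$ is $10t$-connected and $D^*$ is $12t$-connected.
\end{lemma}

\begin{proof}
In either orientation, let $(P,Z,Q)$ be a partition of the vertices with $P,Q\ne\emptyset$, $|Z|<12t$, and no arc from $P$ to $Q$.
Each block meets exactly one of $P$ and $Q$.
A connector outside $Z$ lies on the same side as both of its blocks, so both sides contain blocks.
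If $A_{\sigma i}$ and $C_\sigma$ lie on different sides, then $Z$ contains their $8t$ connectors.
This happens for at most one pair $(\sigma,i)$.

If it happens for no pair, then the two halves lie on different sides, and $Z$ covers the cross arcs from one half to the other.
These arcs contain a matching of size $10t$ in $D$, and of size $12t$ in $D^*$.

If it happens for $(\sigma,i)$, then one of $A_{\sigma1}$ and $A_{\sigma2}$ lies on the side opposite to all blocks of the other half.
So $Z$ covers all cross arcs leaving that block or all cross arcs entering it.
These arcs contain a matching of size $2t$ in $D$, and of size $4t$ in $D^*$.
In addition, $Z$ contains $8t$ connectors.

In both cases we obtain $|Z|\ge10t$ for $D$ and a contradiction for $D^*$.
\end{proof}

Now let $D'$ be any $10t$-connected orientation of $G$ that contains all cross arcs of $D$.
Each half has exactly $10t$ out-neighbors in $D'$, so $\kappa(D')=10t$.
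Flipping a cross arc with tail in $C_\sigma$ leaves half $\sigma$ with only $10t-1$ out-neighbors.
The out-neighbors of $A_{\sigma i}$ are $2t$ heads and at most $8t$ connectors.
Flipping a cross arc with tail in $A_{\sigma i}$ removes one of these heads and leaves at most $10t-1$ out-neighbors.
Hence no cross arc of $D'$ can be flipped within $\GG_{10t}(G)$.

It follows that every orientation in the component of $D$ contains the cross arcs of $D$ and has vertex-connectivity $10t$.
In particular, $D^*$ lies in a different component.
\qed

\section{Concluding Remarks}\label{sec:conclusion}

Theorems~\ref{thm:main} and~\ref{thm:flip} determine the order of the connectivity needed for monotone flips and for a connected edge-flip graph.
They do not determine the exact thresholds.
The natural candidates are $2k$ and $2k+1$, in analogy with~\cite{Ito,Kob}.
The first would imply the conjecture of Thomassen and Jackson, which remains open.
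By Theorem~\ref{thm:direct}, any improvement of Theorem~\ref{thm:target} carries over to both flip theorems with a loss of a factor $36$.

Theorems~\ref{thm:direct} and~\ref{thm:barrier} show that the fraction of $\kappa^*(G)$ that monotone flips are guaranteed to reach lies asymptotically between $1/36$ and $5/6$.
Its exact value is unknown.
We also leave open the complexity of deciding whether two given orientations lie in the same component of $\GG_k(G)$.

\end{document}
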